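\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{\Large\bf Free Fokker--Planck equation, multi-matrix integrals and planar maps up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{120mm}
\begin{center}{\bf Abstract}\end{center}
We study the free Fokker--Planck dynamics in $n$ non-commuting variables, and the matrix diffusion approximating it, for a polynomial potential $V=\frac12\sum x_i^2-W$. We assume only that $W$ lies in the domain of convergence of the generating series of coloured planar maps, so $V$ need be neither convex nor confining. We prove that this series is a tracial state, and that the free dynamics started from an open set containing $0$ converges to it exponentially fast in operator norm. For nonnegative couplings the range is sharp. We also prove that the $N\times N$ matrix model has a metastable state whose free energy and moments have the 't~Hooft expansion to all orders, and that the planar state generates the $C^*$-algebra of $n$ free semicircular variables. For general multi-matrix potentials, such results were known at small coupling or under convexity. In one variable we obtain the convergence conjectured by Biane and Speicher for $V=x^2/2+\lambda x^4/4$ on the whole interval $-1/12<\lambda<0$.
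\end{minipage}
\end{center}

\noindent{\bf Key words and phrases:} Free Fokker--Planck equation, Dyson Brownian motion, multi-matrix models, planar maps, topological expansion, free transport.

\section{Introduction}

\subsection{Background}

Let $\mathscr P=\mathbb C\langle x_1,\dots,x_n\rangle$, let $W\in\mathscr P$ be self-adjoint without constant term, and put $V=\frac12\sum x_i^2-W$. On monomials define
$$\partial_iq=\sum_{q=q_1x_iq_2}q_1\otimes q_2,\qquad D_iq=\sum_{q=q_1x_iq_2}q_2q_1,$$
and write $D=(D_1,\dots,D_n)$. Let $\mathcal H_N$ be the space of $N\times N$ Hermitian matrices and $\tr=N^{-1}\Tr$. Let $H^N$ be an $n$-tuple of independent Hermitian Brownian motions with $\E\tr H_i^N(t)^2=t$, and let $\gamma_N$ be the law of $H^N(1)$. The diffusion
\begin{equation}\label{MSDE}
dX^N=dH^N-\tfrac12X^Ndt+\tfrac12DW(X^N)\,dt
\end{equation}
on $\mathcal H_N^n$ is symmetric with respect to $e^{N\Tr W}\gamma_N$. Its large $N$ counterpart is the free diffusion of Biane and Speicher \cite{BS01},
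\begin{equation}\label{FSDE}
dX=dS-\tfrac12X\,dt+\tfrac12DW(X)\,dt,
\end{equation}
where $S$ is an $n$-dimensional free Brownian motion.

For $n=1$, the eigenvalues of (\ref{MSDE}) form the generalized Dyson Brownian motion with $\beta=2$, and the spectral distribution $\mu_t$ of (\ref{FSDE}) solves the McKean--Vlasov equation
\begin{equation}\label{MV}
\partial_t\mu_t=\partial_x\left[\mu_t\left(\tfrac12V'-{\rm P.V.}\int\frac{\mu_t(dy)}{x-y}\right)\right].
\end{equation}
Li, Li and Xie \cite{LLX} proved convergence to equilibrium for (\ref{MV}) when $V$ is convex, and listed several conjectures for non-convex $V$. The one on the quartic double well was settled by Donati-Martin, Groux and Ma\"{\i}da \cite{DGM}. The last one, taken from \cite{BS01}, concerns the non-confining potential $x^2/2+\lambda x^4/4$ with small $\lambda<0$. Mustapha \cite{Mus} proved it for $|\lambda|<1/(81+36\sqrt5)$.

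\subsection{Motivation}

A negative $\lambda$ is the sign for which the model counts maps with positive weights. According to 't~Hooft \cite{tH} and Br\'ezin, Itzykson, Parisi and Zuber \cite{BIPZ}, a matrix integral should expand in powers of $N^{-2}$, with the generating series of maps of genus $g$ as its $g$-th coefficient. With several matrices the maps are coloured, and describe statistical mechanics on random surfaces. Large maps are governed by the boundary of the domain of convergence, which is $\lambda=-1/12$ in the quartic case. One therefore wants to know whether the dynamics, the integral and the series describe the same object all the way to this boundary.

Apart from models that reduce to eigenvalue integrals, the rigorous theory in several variables has three regimes. For small $W$, the expansion was justified by Guionnet and Maurel-Segala \cite{GM06,GM07} and Maurel-Segala \cite{MS}, and Guionnet and Shlyakhtenko \cite{GS14} identified the operator algebras of the limit. For suitably convex $V$, dynamics, transport and expansions are treated in \cite{GS09,DGS,Jek,JNP}. Some low temperature models are analysed in \cite{GM22}. Jekel, Nikitopoulos and Parraud \cite{JNP} describe the non-convex case as largely open.

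Convexity is in general lost before the critical point. The quartic potential, for instance, is not convex on the support of the limiting measure once $\lambda<-1/16$. We shall use the convergence of the planar series as our only hypothesis.

\subsection{Maps and subcritical potentials}

Draw a non-constant monomial $x_{i_1}\cdots x_{i_p}$ as a vertex with $p$ cyclically ordered half-edges of colours $i_1,\dots,i_p$, the first being marked. Let $\mathcal M_g(q_1,\dots,q_k)$ count the colour-preserving pairings of the half-edges of these $k$ labelled vertices that give a connected map of genus $g$. Set $\mathcal M_0(1)=1$, let all other values with a constant argument be zero, and extend multilinearly. With $k$ copies of $W$, put $m_{g,k}(P)=\mathcal M_g(P,W,\dots,W)/k!$ and
$$\tau^g_W(P)=\sum_{k\ge0}m_{g,k}(P),\qquad \tau_W=\tau^0_W,\qquad F_g(W)=\sum_{k\geq0}\frac{m_{g,k}(W)}{k+1}.$$
We use two classical identities between formal power series; see \cite{GM06,MS}. They are Wick's formula
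\begin{equation}\label{Wick}
\frac{\int\tr P\,e^{zN\Tr W}d\gamma_N}{\int e^{zN\Tr W}d\gamma_N}=\sum_{k\ge0}z^kp_k(N),\qquad p_k(N)=\sum_{g\ge0}N^{-2g}m_{g,k}(P),
\end{equation}
in which each $p_k$ is a finite sum, and the Schwinger--Dyson equation
\begin{equation}\label{SD}
\tau_W(x_iP)=\tau_W\otimes\tau_W(\partial_iP)+\tau_W(D_iW\,P).
\end{equation}
Let $|P|$ be the polynomial whose coefficients are the moduli of those of $P$, and let $\ell=x_1+\dots+x_n$.

\begin{definition}\label{sub}
$W$ is subcritical if, for some $\epsilon>0$, the power series $z\mapsto F_0(z(|W|+\epsilon\ell))$ has radius of convergence greater than $1$.
\end{definition}

Regard $F_0$ as a power series in the coefficients of the polynomials of degree at most $d$. Its domain of convergence is, as usual, the interior of the set where it converges absolutely. Every self-adjoint $W$ in this domain is subcritical.

\subsection{Main results}

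The norm of a tuple is the largest operator norm of its entries. A law is the functional $P\mapsto\tau(P(Y))$ of a bounded self-adjoint tuple $Y$ in a von Neumann algebra with a faithful normal tracial state $\tau$.

\begin{theorem}\label{Th1}
(i) Let $W$ be subcritical. Then $\tau_W(P)$ converges absolutely for all $P$, and $\tau_W$ is the law of a stationary solution $X(t)$ of (\ref{FSDE}).

\noindent(ii) Let $W$ be subcritical, with $\epsilon$ as in Definition \ref{sub}. There are $\delta_0,c,C>0$ with the following property. Let $Y$ be a self-adjoint tuple in an algebra $\mathscr B$ free from $S$. Suppose that $\|Y\|\le\epsilon$, or that $Y$ is within $\delta_0$ of a tuple in $\mathscr B$ with law $\tau_{rW}$ for some $r\in[0,1]$. Then the solution $X^Y$ of (\ref{FSDE}) starting from $Y$ is global, and
$$\|X^Y(t)-X(t)\|\le Ce^{-ct},\qquad t\ge0.$$
(iii) Conversely, if $W$ has nonnegative coefficients and the solution starting from $0$ is global and bounded, then $F_0(W)<\infty$.
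\end{theorem}

For the matrix result, enumerate the polynomials with coefficients in $\mathbb Q+i\mathbb Q$ as $P_1,P_2,\dots$, beginning with $x_1,\dots,x_n$. Strong convergence is metrized by
$$\dist(Y,Y')=\sum_j2^{-j}\min\Big\{1,\ |\tau P_j(Y)-\tau P_j(Y')|+\big|\|P_j(Y)\|-\|P_j(Y')\|\big|\Big\},$$
where $\tau=\tr$ for matrices. Put
$$\Gamma_N(W,\eta)=\{Y\in\mathcal H_N^n:\dist(Y,X(0))<\eta\},\qquad \mathcal Z_N=\int_{\Gamma_N(W,\eta)}e^{N\Tr W}d\gamma_N,$$
and let $\mu_N$ be the normalized restriction of $e^{N\Tr W}\gamma_N$ to $\Gamma_N(W,\eta)$.

\begin{theorem}\label{Th2}
Let $W$ be subcritical. Then all the series $F_g(W)$ and $\tau_W^g(P)$ converge absolutely. There is $\eta_0>0$ such that the following holds for each fixed $\eta\in(0,\eta_0]$ and all large $N$.

\noindent(i) For every $G\ge0$ and $P\in\mathscr P$,
\begin{align}
N^{-2}\log\mathcal Z_N&=\sum_{g=0}^GN^{-2g}F_g(W)+O(N^{-2G-2}),\label{expF}\\
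\int\tr P\,d\mu_N&=\sum_{g=0}^GN^{-2g}\tau_W^g(P)+O(N^{-2G-2}).\label{expP}
\end{align}
(ii) For every $\eta'>0$ there is $c>0$ with $\mu_N(\Gamma_N(W,\eta'))\ge1-e^{-cN}$.

\noindent(iii) There are $R_0,c>0$ with the following property. Start (\ref{MSDE}) at $0$ or at a point of $\Gamma_N(W,\eta_0)$, and let $\zeta$ be the first time its norm reaches $R_0$. Then $\mathbb P(\zeta\le e^{cN})\le e^{-cN}$, and $\E[\tr P(X^N(t));\,t<\zeta]$ has the expansion (\ref{expP}) uniformly for $\sqrt N\le t\le e^{cN}$.
\end{theorem}

\begin{theorem}\label{Th3}
Suppose that $z\mapsto F_0(z|W|)$ has radius of convergence greater than $1$, as it does if $W$ is subcritical. Let $\s_1,\dots,\s_n$ be free standard semicircular variables. There is a self-adjoint tuple $A$ with law $\tau_W$ such that
$$C^*(1,A_1,\dots,A_n)=C^*(1,\s_1,\dots,\s_n).$$
In particular, the von Neumann algebra of $\tau_W$ is $L(\mathbb F_n)$.
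\end{theorem}

The one-variable quartic case is Corollary \ref{Cor} below.

\subsection{Remarks}

\begin{remark}\rm
Suppose that $W$ has nonnegative coefficients, the linear ones being positive, and let $r_c$ be the radius of convergence of $F_0(zW)$. Then $rW$ is subcritical exactly for $0\le r<r_c$. For $r>r_c$ the planar series diverges and the free diffusion starting from $0$ is not bounded. Thus only the critical point itself is left open. For coefficients of mixed signs our condition is sufficient but not necessary, and it complements the results for convex potentials.
\end{remark}

\begin{remark}\rm
The integral in Theorem \ref{Th2} has to be restricted, since the full integral diverges whenever $W$ has nonnegative coefficients and degree at least $3$. The size $\eta$ of the domain is independent of $N$, and part (iii) gives the expansion without reference to this domain. When the full integral does converge, we do not claim that this state dominates it.
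\end{remark}

\begin{remark}\rm
The proofs rest on three observations. First, for nonnegative couplings the terms of the tree expansion of Parisi and Wu \cite{PW} preserve positive functions in Fock space. Bo\.zejko's inequality then turns the finiteness of one second moment into operator norm bounds. Second, two applications of the three circles theorem turn these bounds into stability, and this replaces convexity. Third, positivity controls every genus by an estimate in a smaller dimension, in the spirit of the polynomial method of \cite{CGTV}. In Section 5, the operator $\Xi$ comes from \cite{GM07}, and the construction of transport by a flow in the coupling follows \cite{DGS}. Expansions of free diffusions in the couplings also appear in \cite{GS09}.
\end{remark}

Section 2 sums the tree expansion and proves parts (i) and (iii) of Theorem \ref{Th1}. Part (ii) is proved in Section 3, Theorem \ref{Th2} in Section 4, and Theorem \ref{Th3} in Section 5. Section 6 returns to the quartic potential.

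Throughout, $d=\max(2,\deg W)$, and $[z^k]$ extracts a coefficient. The constants $C,c>0$ may change from line to line. They may depend on $W$ and on a test polynomial $P$, but not on $N$, $k$ or $t$.

\section{Tree expansion and positivity}

\subsection{Domination in Fock space}

Let $\mathfrak F=\bigoplus_{m\ge0}L^2((\mathbb R\times\{1,\dots,n\})^m)$. For real $h\in L^2(\mathbb R\times\{1,\dots,n\})$, let $\s(h)$ be the sum of the left creation and annihilation operators of $h$. These are the integrals $\int h\,dS$ of a two-sided free Brownian motion. They generate a unital $C^*$-algebra $\mathscr S$, on which the vacuum state $\tau$ is a faithful trace.

We regard $\mathfrak F$ as an $L^2$ space of functions, and write $A\ll B$ if
$$|A\xi|\le B|\xi|\quad\text{a.e., for all }\xi\in\mathfrak F.$$
This relation is transitive and is preserved by sums, products and norm limits. It implies $\|A\|\le\|B\|$ and $|\tau(A)|\le\tau(B)$. Moreover $0\ll\s(h)$ if $h\ge0$. For polynomials, $P\ll Q$ means that $Q-|P|$ has nonnegative coefficients. For tuples, both relations are understood entrywise.

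Say that $A\in\mathscr S$ has degree at most $m$ if it is a norm limit of polynomials of degree at most $m$ in the $\s(h)$. Bo\.zejko's inequality \cite{Boz}, \cite[Theorem 5.3.4]{BS98} states that $\|A\|\le(j+1)\tau(A^*A)^{1/2}$ on the $j$-th Wigner chaos. By Cauchy--Schwarz,
\begin{equation}\label{Boz}
\|A\|\le(m+1)^{3/2}\tau(A^*A)^{1/2}\qquad\text{if $A$ has degree at most $m$}.
\end{equation}

\subsection{The tree expansion}

We replace $W$ by $zW$ with $z$ complex, and allow initial data that are not self-adjoint. Put
$$Z(t)=\int_{-\infty}^te^{-(t-u)/2}dS(u),\qquad Z^+(t)=Z(t)-e^{-t/2}Z(0)=\int_0^te^{-(t-u)/2}dS(u).$$
The stationary solution and the solution starting from $Y$ satisfy
\begin{align}
X_z(t)&=Z(t)+\frac z2\int_{-\infty}^te^{-(t-u)/2}DW(X_z(u))\,du,\label{stat}\\
X^Y_z(t)&=e^{-t/2}Y+Z^+(t)+\frac z2\int_0^te^{-(t-u)/2}DW(X^Y_z(u))\,du.\label{mild}
\end{align}
Comparing powers of $z$ gives unique formal solutions $\sum z^kX^{[k]}$ and $\sum z^kX^{Y,[k]}$. Each $X^{[k]}$ is stationary and self-adjoint, and has degree at most $dk+1$ by induction. A superscript $N$ denotes the same objects driven by a two-sided $H^N$.

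\begin{lemma}\label{crude}
Let $\|Y\|\le R'$. There is $C=C(W,R')$ such that
$$\|X^{[k]}(t)\|+\|X^{Y,[k]}(t)\|\le C^{k+1},\qquad\|X^{Y,[k]}(t)-X^{[k]}(t)\|\le C^{k+1}e^{-t/4}.$$
The same bounds hold for matrices in the norm $(\E\|\cdot\|^p)^{1/p}$, provided $p(dk+1)\le N$.
\end{lemma}
{\it Proof}. Unfolding the recursion writes each entry of $X^{[k]}(t)$ as a sum over at most $C^k$ decorated planar rooted trees, with coefficients bounded by $C^k$. Each tree has $k$ inner vertices and at most $dk+1$ leaves, and its term is the following average. Place each inner vertex an independent exponential time of mean $2$ before its parent, or before $t$ for the top vertex. Then take the ordered product over the leaves of factors $Z_j(u)$, where $u$ is the time of the vertex carrying the leaf.

For $X^{Y,[k]}(t)$, add $e^{-u/2}(Y_j-Z_j(0))$ to each factor and discard configurations containing a negative time. The first bound follows. If $\sigma$ is the sum of the $k$ delays, all times are at least $t-\sigma$. So the two integrands differ by at most
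$$C^{k+1}\min(1,e^{-(t-\sigma)/2})\le C^{k+1}e^{-(t-\sigma)/4},$$
and the average of $e^{\sigma/4}$ is $2^k$. For matrices use H\"older's inequality and the bound $\E\|H^N(1)\|^p\le C^p$, valid for $p\le N$. \qed

\begin{lemma}\label{PWlem}
For all $P$, $k$ and $t$,
$$\E[z^k]\tr P(X_z^N(t))=p_k(N),\qquad [z^k]\tau(P(X_z(t)))=m_{0,k}(P).$$
\end{lemma}
{\it Proof}. Write the generator of the matrix diffusion as $\mathcal L_0+z\mathcal L_1$. Both operators preserve polynomial functions $f$ on $\mathcal H_N^n$, and $\mathcal L_0$ is the Ornstein--Uhlenbeck generator. By It\^o's formula and stationarity, the functional $f\mapsto\E f(X_z^N(t))\in\mathbb C[[z]]$ annihilates $(\mathcal L_0+z\mathcal L_1)f$. So does the formal Gibbs state in (\ref{Wick}), by Gaussian integration by parts. Both functionals send $1$ to $1$.

Every polynomial function is a constant plus $\mathcal L_0$ of a polynomial function. Hence the two functionals agree, by induction on the order in $z$. The second identity follows as $N\to\infty$, by asymptotic freeness and dominated convergence in the tree averages. \qed

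\begin{lemma}\label{sum}
Let $U\gg0$ be self-adjoint, of degree at most $d$ and without constant term. Suppose that $F_0(zU)$ has radius of convergence greater than $1$. Let $A_z=\sum z^kA^{[k]}$ be a formal series of self-adjoint tuples in $\mathscr S$ such that $0\ll A^{[k]}$, the degree of $A^{[k]}$ is at most $dk+1$, and $\tau(P(A_z))=\tau_{zU}(P)$ for all $P$. Then $\|A^{[k]}\|\le C\rho^{-k}$ for some $\rho>1$.
\end{lemma}
{\it Proof}. Take $\rho_1>1$ below the radius of convergence. Since $\frac d{dz}F_0(zU)=\tau_{zU}(U)$, equation (\ref{SD}) with $P=x_i$ gives
$$\sum_i\tau_{\rho_1U}(x_i^2)\le n+d\rho_1\tau_{\rho_1U}(U)<\infty.$$
All the numbers $\tau(A_i^{[j]}A_i^{[k]})$ are nonnegative, so $\rho_1^{2k}\tau((A_i^{[k]})^2)\le\tau_{\rho_1U}(x_i^2)$. By (\ref{Boz}), any $\rho\in(1,\rho_1)$ will do. \qed

\subsection{Proof of Theorem \ref{Th1} (i) and (iii)}

Let $W$ be subcritical. Fix $\kappa>1$ so close to $1$ that
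$$U=\kappa^d|W|+\epsilon\ell$$
satisfies the hypothesis of Lemma \ref{sum}. Let $X_U^{[k]}\gg0$ be the stationary tree coefficients for $U$. By Lemmas \ref{PWlem} and \ref{sum}, the series
$$\bar X(t)=\kappa\sum_kX_U^{[k]}(t)$$
converges in norm, uniformly in $t$. Put $R=\|\bar X(0)\|$. For $|z|\le\kappa^2$ we have $zW\ll U$, and hence $z^kX^{[k]}\ll X_U^{[k]}$ by induction. Thus $X_z=\sum z^kX^{[k]}$ converges absolutely and uniformly, solves (\ref{stat}), and satisfies
\begin{equation}\label{dom}
\kappa X_z(t)\ll\bar X(t),\qquad|z|\le\kappa^2.
\end{equation}
By Lemma \ref{PWlem}, $X_r(t)$ has law $\tau_{rW}$ for $r\in[0,1]$, and the series $\tau_{rW}(P)$ converge absolutely. This proves (i), with $X=X_1$.

For later use, note that $\bar X$ solves (\ref{stat}) with $Z$ replaced by $\kappa Z$ and the drift $zDW(\cdot)$ replaced by $\kappa DU(\cdot/\kappa)$. As $DW$ has degree at most $d-1$, it follows that $\bar X_i(t)\gg\epsilon1$ and
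\begin{equation}\label{super}
\bar X(t)\gg e^{-t/2}\bar X(0)+Z^+(t)+\frac{\kappa^2}2\int_0^te^{-(t-u)/2}D|W|(\bar X(u))\,du.
\end{equation}

For (iii), let $W\gg0$ and suppose that the solution $X^0$ is global and bounded. Picard iteration on successive short intervals shows that $X^0(t)\gg0$. Induction on $K$ in (\ref{mild}) then gives $\sum_{k\le K}X^{0,[k]}(t)\ll X^0(t)$. Hence
$$\sum_{k\le K}[z^k]\tau(W(X^0_z(t)))\le\tau(W(X^0(t)))\le C.$$
Let $t\to\infty$ and use Lemmas \ref{crude} and \ref{PWlem}. We obtain $\sum_{k\le K}m_{0,k}(W)\le C$ for all $K$, so $F_0(W)<\infty$. \qed

\section{Stability in operator norm}

In this section and the next, $W$ is subcritical and $\kappa,\bar X,R$ are as above.

\subsection{Filtered algebras}

The following setting covers both free and matrix noise.

\begin{definition}
A filtered algebra is a unital $C^*$-algebra $\A\supset\mathscr S$ with an increasing family of unital $C^*$-subalgebras $(\A_t)_{t\in\mathbb R}$, subject to two conditions. First, $\s(h)\in\A_t$ if $h$ vanishes after time $t$. Second, if $Y_1,\dots,Y_p\in\A_t$ satisfy $\|Y_j\|\le r_j$, and $h_1,\dots,h_q\ge0$ vanish before time $t$, then for every polynomial $P$,
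\begin{equation}\label{M}
\|P(Y_1,\dots,Y_p,\s(h_1),\dots,\s(h_q))\|\le\big\||P|(r_1,\dots,r_p,\s(h_1),\dots,\s(h_q))\big\|.
\end{equation}
\end{definition}

A time translate of a filtered algebra is again one.

The basic example is the tracial free product of a von Neumann algebra $\mathscr B$ with $\mathscr S''$, where $\A_t$ is generated by $\mathscr B$ and the noise before time $t$. To check (\ref{M}), let $B$ and $\bar B$ be the operators on its two sides. The free Wick formula expands $\tau((B^*B)^m)$ over non-crossing pairings of the $\s(h_j)$. Each pairing contributes nonnegative covariances times traces of words in the $Y_j$ and $Y_j^*$. Bounding these traces by the corresponding products of the $r_j$ gives $\tau((B^*B)^m)\le\tau((\bar B^*\bar B)^m)$. Now take $2m$-th roots and let $m\to\infty$.

\begin{lemma}\label{three}
Let $1\le\sigma'<\sigma$. In a Banach algebra, consider two families $X_z,X'_z$ of solutions on $[t_0,t_0+t]$, with coupling $z$ and the same continuous noise. Suppose they are bounded by $R'$, holomorphic in $|z|<\sigma$ and continuous in $|z|\le\sigma$. Then, with $c=c(W,R',\sigma,\sigma')>0$,
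$$\|X_z(t_0+t)-X'_z(t_0+t)\|\le2R'e^{-ct},\qquad|z|\le\sigma'.$$
\end{lemma}
{\it Proof}. Let $L\geq1$ be a Lipschitz constant for $DW$ on the ball of radius $R'$. For $|z|\le1/(2L)$, Gronwall's inequality bounds the difference by $2R'e^{-t/4}$. On $|z|=\sigma$ it is bounded by $2R'$. Apply Hadamard's three circles theorem. \qed

\subsection{The stability estimate}

\begin{proposition}\label{stab}
There are $\delta,C_1,c_1>0$ with the following property. In any filtered algebra, let $|z|\le\kappa$ and let $Y\in\A_0^n$ satisfy one of the conditions
\begin{center}
(a) $\|Y\|\le\epsilon$;\qquad(b) $Y\in\mathscr S^n$ and $Y\ll\bar X(0)$;\qquad(c) $\|Y-X_z(0)\|\le\delta$.
\end{center}
Then $X_z^Y$ is global and bounded by $R+1$, and $\|X_z^Y(t)-X_z(t)\|\le C_1e^{-c_1t}$.
\end{proposition}
{\it Proof}. \textbf{(1)} Let $|z|\le\kappa^2$ and consider the Picard iterates of (\ref{mild}), beginning with the zero function. In case (b) they are dominated by $\bar X$, by (\ref{super}). This applies in particular to the iterates for the potential $\kappa^2|W|$ and the initial tuple $(\epsilon1,\dots,\epsilon1)$.

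In case (a), approximate the integrals by Riemann sums. Each iterate becomes a polynomial in $Y$ and finitely many $Z^+(u)$. By (\ref{M}), its norm is at most that of the iterate just mentioned.

In both cases the iterates are therefore bounded by $R$. Since $DW$ is Lipschitz on this ball, they converge on bounded time intervals, uniformly in $z$ and $Y$. The solution is thus global, bounded by $R$, and holomorphic in the parameters. Lemma \ref{three} with $\sigma=\kappa^2$ and $\sigma'=\kappa$ gives $c_0>0$ such that
\begin{equation}\label{sync}
\|X_z^Y(t)-X_z(t)\|\le2Re^{-c_0t},\qquad|z|\le\kappa,
\end{equation}
in cases (a) and (b).

\textbf{(2)} Let $J_{u,t}$ be the propagator of the equation linearized along $X_z$. Define
$$\phi(t)=\sup\|J_{0,t}\Delta\|,$$
where the supremum is over all filtered algebras, all $|z|\le\kappa$, and all $\Delta\in\A_0^n$ with $\|\Delta\|\le1$. Then $\phi(t)\le e^{Ct}$. By time translation,
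\begin{equation}\label{prop}
\|J_{u,t}\Delta\|\le\phi(t-u)\|\Delta\|,\qquad\Delta\in\A_u^n.
\end{equation}
Let $\Lambda$ be the infimum of the numbers $\mu$ for which $e^{-\mu t}\phi(t)$ is bounded. We claim that $\Lambda\le-c_0$.

Fix $\mu>\Lambda$ and $\Delta\in\A_0^n$ with $\|\Delta\|\le1$. For complex $|w|\le\kappa$, the tuple $wX_z(0)$ satisfies (b), by (\ref{dom}). Put
$$\Delta_w(t)=\frac d{dy}\Big|_{y=0}X_z^{wX_z(0)+y\Delta}(t)\in\A_t^n.$$
This is holomorphic in $w$, and $\Delta_1(t)=J_{0,t}\Delta$. It solves a linear equation whose coefficients lie in $\A_t$ and, by (\ref{sync}), differ by $O(e^{-c_0t})$ from those defining $J$. Duhamel's formula and (\ref{prop}) give
$$\|\Delta_w(t)\|\le\phi(t)+C\int_0^t\phi(t-u)e^{-c_0u}\|\Delta_w(u)\|\,du.$$
By Gronwall's inequality, $\|\Delta_w(t)\|\le C_\mu e^{\mu t}$ for $|w|\le\kappa$.

Now let $w_0=\epsilon/(2R)<1$. If $|w|\le w_0$ and $|y|\le\epsilon/2$, the tuple $wX_z(0)+y\Delta$ satisfies (a). So (\ref{sync}) and Cauchy's estimate in $y$ give $\|\Delta_w(t)\|\le Ce^{-c_0t}$ for $|w|\le w_0$.

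Apply the three circles theorem in $w$, with $\theta=\log(1/w_0)/\log(\kappa/w_0)\in(0,1)$. All constants are uniform in the filtered algebra, in $z$ and in $\Delta$, so
$$\phi(t)\le C'_\mu e^{(\theta\mu-(1-\theta)c_0)t}.$$
If $\Lambda$ is finite, letting $\mu\downarrow\Lambda$ gives $\Lambda\le\theta\Lambda-(1-\theta)c_0$. This proves the claim.

\textbf{(3)} Put $c_1=c_0/2$, so that $\phi(t)\le Me^{-c_1t}$ for some $M\geq1$. In case (c), let $E(t)=X_z^Y(t)-X_z(t)\in\A_t^n$. As long as $\|E\|\le1$, the nonlinear remainder in the equation for $E$ lies in $\A_t^n$ and is $O(\|E(t)\|^2)$. By (\ref{prop}),
$$\|E(t)\|\le Me^{-c_1t}\delta+C\int_0^te^{-c_1(t-u)}\|E(u)\|^2du.$$
Choose $\delta$ with $2M\delta<1$ and $4CM\delta<c_1$. A continuity argument gives $\|E(t)\|\le2M\delta e^{-c_1t}$ for all $t$. \qed

Fix $T_0$ with $C_1e^{-c_1T_0}\le\delta/8$. In all three cases,
\begin{equation}\label{block}
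\sup_{t\le T_0}\|X_z^Y(t)\|\le R+1,\qquad\|X_z^Y(T_0)-X_z^0(T_0)\|\le\delta/4.
\end{equation}
Property (\ref{block}) involves only the $C^*$-algebra generated by $Y$ and the increments of the noise after time $0$.

\subsection{Proof of Theorem \ref{Th1} (ii)}

Work in the free product described in Section 3.1, with $z=1$. The case $\|Y\|\le\epsilon$ is case (a) above.

Let $Y'\in\mathscr B^n$ have law $\tau_{rW}$. Together with the increments after time $0$, it has the same joint law as $X_r(0)$, which satisfies (b). The traces are faithful, so (\ref{block}) holds for $Y'$. Hence $\|X_1^{Y'}(T_0)-X_1(T_0)\|\le3\delta/8$.

If $\|Y-Y'\|\le\delta_0$ with $\delta_0$ small, Gronwall's inequality shows that $X_1^Y$ exists on $[0,T_0]$ and that $\|X_1^Y(T_0)-X_1(T_0)\|\le\delta$. Apply case (c) from time $T_0$. \qed

\section{Matrix diffusions and the topological expansion}

\subsection{Random matrices as a filtered algebra}

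Let $\mathcal F_t$ be the filtration of the increments of the two-sided motion $H^N$, and write $H^N(h)=\int h\,dH^N$. Call a sequence of events {\it exponentially likely} if their probabilities are at least $1-e^{-cN}$ for some $c>0$ and all large $N$.

We use two theorems. By Haagerup and Thorbj{\o}rnsen \cite{HT}, the norm and normalized trace of any polynomial in independent GUE matrices converge almost surely to those of the same polynomial in free semicircular variables. By Male \cite{Male}, this holds jointly with any strongly convergent sequence of deterministic tuples whose limit has a faithful trace, the semicircular variables being free from that limit. By Gaussian concentration, these norms and traces are exponentially likely to lie within any fixed distance of their limits.

Let $N$ run through an infinite set of integers. For a sequence $B=(B_N)$ of random matrices, put
$$\|B\|_*=\inf\{r:\ \{\|B_N\|\le r\}\text{ is exponentially likely}\}.$$
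This is a $C^*$-seminorm on the sequences for which it is finite. Let $\A$ be the separated completion, and let $\A_t$ be the closure of the $\mathcal F_t$-measurable sequences. We say that a sequence {\it represents} its class in $\A$. By \cite{HT}, the map $\s(h)\mapsto(H^N(h))$ embeds $\mathscr S$ isometrically in $\A$.

\begin{lemma}
$(\A,\A_t)$ is a filtered algebra.
\end{lemma}
{\it Proof}. We check (\ref{M}). By continuity in the $Y_j$ and $r_j$, we may assume that the $Y_j$ are $\mathcal F_t$-measurable sequences with $\|Y_{j,N}\|\le r_j$ surely. Put $B_N=P(Y_N,H^N(h))$ and $\bar B_N=|P|(r,H^N(h))$.

Condition on $\mathcal F_t$ and expand $\E\Tr(B_N^*B_N)^m$ by Wick's formula. Each pairing contributes a nonnegative number times a product of traces of words in the $Y_{j,N}$ and their adjoints. Each trace is at most $N$ times the corresponding product of the $r_j$ in modulus. Hence
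$$\E\|B_N\|^{2m}\le\E\Tr(\bar B_N^*\bar B_N)^m\le N\,\E\|\bar B_N\|^{2m}.$$
Let $a>\|\bar B\|_*$ and $m=\lfloor\alpha N\rfloor$. For small $\alpha>0$, Cauchy--Schwarz gives
$$\E\|\bar B_N\|^{2m}\le a^{2m}+e^{-cN}C^m\le2a^{2m}.$$
Markov's inequality yields $\|B\|_*\le a$. \qed

\begin{lemma}\label{transfer}
Let $z_N\to z$, and let the $\mathcal F_0$-measurable sequence $Y_N$ represent $Y\in\A_0^n$. Suppose that $X_z^Y$ exists on $[0,T]$ and is bounded by $R'$. Then it is exponentially likely that $X_{z_N}^{N,Y_N}$ exists on $[0,T]$ and is bounded by $R'+1$. Its value at time $T$ represents $X_z^Y(T)$.
\end{lemma}
{\it Proof}. Consider the Euler scheme with coupling $z$ and step $T/m$. Suppose that the noise oscillates by at most $\omega$ during each step, and that $e=\omega+1/m+|z'-z|$ is small in terms of $R'$ and $T$. The usual Gronwall estimate holds in any Banach algebra: if either the scheme or the solution with coupling $z'$ is bounded by $R'+1/2$, then both are defined and bounded by $R'+1$ on $[0,T]$, and they differ by at most $Ce$ at the grid times.

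For $S$ we may take $\omega=2\sqrt{T/m}$. For $H^N$, L\'evy's maximal inequality makes $\omega\le3\sqrt{T/m}$ exponentially likely. The values of the scheme are polynomials in the initial tuple and finitely many increments, so the matrix scheme represents the scheme in $\A$. Apply the estimate first in $\A$ and then to matrices, and let $m\to\infty$. \qed

\subsection{Confinement for complex couplings}

For $0<\eta_0\le2^{-n}$, put
$$\Omega_N=\{0\}\cup\bigcup_{0\le r\le1}\Gamma_N(rW,\eta_0).$$
This set is contained in the ball of radius $R+1$.

\begin{proposition}\label{conf}
There are $\eta_0,c>0$ such that the following holds for all large $N$ and all $Y\in\Omega_N$. On an event $E_Y$ of probability at least $1-e^{-cN}$, the solutions $X_z^{N,Y}$ exist on $[0,2\sqrt N]$ and are bounded by $R+3$, simultaneously for all $|z|\le\kappa$.
\end{proposition}
{\it Proof}. \textbf{(1)} Fix $|z|\le\kappa$. Let $B_j$ be the value at time $jT_0$ of the matrix solution started from $0$ at time $(j-1)T_0$. Set $B_j=0$ if that solution leaves the ball of radius $R+2$. Call $Y$ {\it allowed} if it is a deterministic point of $\Omega_N$, or if it is $\mathcal F_0$-measurable with $\|Y-B_0\|\le\delta/2$.

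We claim that, for suitable $\eta_0,c$ and all large $N$, the event
\begin{equation}\label{one}
\sup_{t\le T_0}\|X_z^{N,Y}(t)\|\le R+2,\qquad\|X_z^{N,Y}(T_0)-B_1\|\le\delta/2
\end{equation}
has probability at least $1-e^{-cN}$, uniformly in $z$ and in allowed $Y$.

Suppose not. Then along some sequence $N\to\infty$, with $\eta_0\to0$ and $z_N\to z$, there are allowed $Y_N$ for which (\ref{one}) fails with probability at least $e^{-o(N)}$. Pass to a subsequence on which one of the following three cases occurs, and form $\A$ along it. Let $Y$ be the class of $(Y_N)$.

If $Y_N=0$, then (\ref{block}) holds by case (a) of Proposition \ref{stab}.

If $\|Y_N-B_0\|\le\delta/2$, note that $B_0$ represents an element within $\delta/8$ of $X_z(0)$, by Lemma \ref{transfer} and the choice of $T_0$. So (\ref{block}) holds by case (c).

In the remaining case, $Y_N$ is deterministic. By norm continuity of $r\mapsto X_r(0)$, we may assume that $Y_N$ converges strongly to $X_r(0)$ for some $r\in[0,1]$. By \cite{HT}, this subsequence can be completed to a strongly convergent sequence in all dimensions. Male's theorem now shows that every polynomial in $Y$ and the increments after time $0$ has the same norm as the corresponding polynomial in $X_r(0)$ and these increments. Since $X_r(0)$ satisfies (b), property (\ref{block}) holds for $Y$.

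In each case Lemma \ref{transfer} makes (\ref{one}) exponentially likely, a contradiction.

\textbf{(2)} Apply the claim successively at the times $jT_0$. At each step $j\ge1$, take as initial tuple the current value if it is within $\delta/2$ of $B_j$, and $B_j$ otherwise. For each fixed $z$, the solution is then bounded by $R+2$ on $[0,2\sqrt N]$ outside an event of probability at most $C\sqrt Ne^{-cN}$.

\textbf{(3)} When this bound holds for $z$, Gronwall's inequality gives the bound $R+3$ for all $z'$ with $|z'-z|\le e^{-C\sqrt N}$. The disc $|z|\le\kappa$ has a net of this mesh with $e^{O(\sqrt N)}$ points. A union bound finishes the proof. \qed

\subsection{The distribution at time $\sqrt N$}

\begin{proposition}\label{main}
The series $\tau^g_W(P)$ converge absolutely. Moreover, the following statements hold uniformly in $Y\in\Omega_N$, $r\in[0,1]$ and $T\in[\sqrt N,2\sqrt N]$.

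\noindent(a) For each $\eta>0$, it is exponentially likely that $X_r^{N,Y}(T)\in\Gamma_N(rW,\eta)$.

\noindent(b) For each $G$ and $P$,
$$\E[\tr P(X_r^{N,Y}(T));\,E_Y]=\sum_{g=0}^GN^{-2g}\tau^g_{rW}(P)+O(N^{-2G-2}).$$
\end{proposition}
{\it Proof}. \textbf{(1)} Fix a large $T'$, and let $\tilde X_z$ be the matrix solution started from $0$ at time $T-T'$. On the intersection of $E_Y$ with the corresponding time translate of $E_0$, Lemma \ref{three} gives
$$\|X_r^{N,Y}(T)-\tilde X_r(T)\|\le Ce^{-cT'}.$$
The tuple $\tilde X_r(T)$ is distributed as $X_r^{N,0}(T')$. Along any sequence $r_N\to r$, the latter represents $X_r^0(T')\in\mathscr S^n$, by Lemma \ref{transfer}. Approximating this element by polynomials and using \cite{HT}, we see that $X_{r_N}^{N,0}(T')$ is exponentially likely to be within any fixed $\dist$ of it.

Finally, $X_r^0(T')$ is within $C_1e^{-c_1T'}$ in norm of $X_r(T')$, which has law $\tau_{rW}$. On bounded sets, $\dist$ is uniformly continuous for the norm. Choosing $T'$ large proves (a). Uniformity in $r$ follows by passing to subsequences, as above.

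\textbf{(2)} Let $b_k=[z^k]\tr P(X_z^{N,Y}(T))$, defined by the formal expansion. On $E_Y$, the function $z\mapsto\tr P(X_z^{N,Y}(T))$ is holomorphic and bounded in $|z|<\kappa$, with Taylor coefficients $b_k$. Hence $|b_k|\le C\kappa^{-k}$ on $E_Y$.

For $k\le N^{1/4}$ and large $N$, Lemmas \ref{crude} and \ref{PWlem} and H\"older's inequality give
$$\E|b_k|^2\le C^{k+1},\qquad|\E b_k-p_k(N)|\le C^{k+1}e^{-T/4}.$$
Since $\mathbb P(E_Y^c)\le e^{-cN}$, it follows that $|\E[b_k;E_Y]-p_k(N)|\le e^{-\sqrt N/5}$. Thus, for $N\ge N_0$,
\begin{align}
|p_k(N)|&\le C\kappa^{-k}\qquad(k\le N^{1/4}),\label{alpha}\\
\E[\tr P(X_r^{N,Y}(T));\,E_Y]&=\sum_{k\le N^{1/4}}r^kp_k(N)+O(\kappa^{-N^{1/4}}).\label{beta}
\end{align}

\textbf{(3)} The potential $|W|$ is subcritical with the same $\kappa$. Let $\bar m_{g,k}\ge|m_{g,k}(P)|$ be the coefficients for $|W|$ and $|P|$. Apply (\ref{alpha}) to this pair, enlarging $N_0$ if necessary, in the dimension $N_k=\max(k^4,N_0)$. This gives
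$$\sum_gN_k^{-2g}\bar m_{g,k}\le C\kappa^{-k}.$$
All terms are nonnegative. Therefore $|m_{g,k}(P)|\le CN_k^{2g}\kappa^{-k}$, which proves absolute convergence. Also, for $N\ge N_k$,
$$\sum_{g>G}N^{-2g}|m_{g,k}(P)|\le C(N_k/N)^{2G+2}\kappa^{-k}.$$
Insert this in (\ref{beta}). The series $\sum_kN_k^{2G+2}\kappa^{-k}$ converges, and its tail beyond $N^{1/4}$ is smaller than any power of $N^{-1}$. This proves (b). \qed

\subsection{Proof of Theorem \ref{Th2}}

Absolute convergence of $F_g(W)$ follows from that of $\tau^g_W(W)$. Put $R_0=R+4$.

\textbf{(1)} Fix $r\in[0,1]$ and let $\pi=e^{rN\Tr W}\gamma_N$. Let $Q$ be the transition kernel at time $\sqrt N$ of the diffusion with coupling $r$, killed when its norm reaches $R_0$. This is a gradient diffusion killed on leaving a bounded domain. So $Q$ is sub-Markovian and symmetric with respect to $\pi$, and $\pi Q\le\pi$.

Let $\mathcal U$ be a Borel set with $\Gamma:=\Gamma_N(rW,\eta')\subset\mathcal U\subset\Omega_N$. By Propositions \ref{conf} and \ref{main}(a), $Q(Y,\Gamma)\ge1-e^{-cN}$ for every $Y\in\Omega_N$. In particular, the open set $\Gamma$ is nonempty. Let $\nu$ be the normalized restriction of $\pi$ to $\mathcal U$. Then $\nu Q\le\pi/\pi(\mathcal U)$, so the restriction of $\nu Q$ to $\Gamma$ is bounded by $\nu$. This restriction has mass at least $1-e^{-cN}$. Consequently,
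\begin{equation}\label{TV}
\nu(\Gamma)\ge1-e^{-cN},\qquad|\nu(f)-\nu Q(f)|\le2e^{-cN}\sup_{\|Y\|\le R_0}|f(Y)|.
\end{equation}
By Proposition \ref{main}(b),
\begin{equation}\label{nu}
\nu(\tr P)=\sum_{g=0}^GN^{-2g}\tau^g_{rW}(P)+O(N^{-2G-2}),
\end{equation}
uniformly in $r$ and $\mathcal U$. Taking $r=1$, $\mathcal U=\Gamma_N(W,\eta)$ and $\eta'\le\eta$ proves (\ref{expP}) and (ii).

\textbf{(2)} Now take $\mathcal U=\Omega_N$, which does not depend on $r$, and denote the corresponding measure by $\nu_r$. Then
$$\log\int_{\Omega_N}e^{N\Tr W}d\gamma_N=\log\gamma_N(\Omega_N)+N^2\int_0^1\nu_r(\tr W)\,dr.$$
The first term on the right is $O(e^{-cN})$, because $\Omega_N\supset\Gamma_N(0,\eta_0)$. By (\ref{TV}) with $r=1$, the left side is $\log\mathcal Z_N+O(e^{-cN})$. Since $\int_0^1\tau^g_{rW}(W)\,dr=F_g(W)$, formula (\ref{nu}) gives (\ref{expF}).

\textbf{(3)} Start the diffusion in $\Omega_N$ and run it for a time in $[\sqrt N,2\sqrt N]$. Except with probability $e^{-c'N}$, it stays bounded by $R+3$ and ends in $\Omega_N$. Any interval $[0,t]$ with $\sqrt N\le t\le e^{c'N/3}$ is a union of at most $e^{c'N/3}$ such steps. The Markov property and a union bound give the estimate on $\zeta$. Proposition \ref{main}(b), applied to the last step, gives the expansion in (iii). \qed

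\section{Free transport: proof of Theorem \ref{Th3}}

\textbf{(1)} We first work with formal series. Write $\tau_z=\tau_{zW}$. Let $\mathscr N$ multiply each monomial by its degree, and let $\Pi$ delete the constant term. On series in $z$ whose coefficients are polynomials without constant term, define $\Xi=\mathscr N-K$, where
$$KP=\Pi\sum_i\Big[(\tau_z\otimes{\rm id}+{\rm id}\otimes\tau_z)(\partial_iD_iP)+\frac z2(D_iW\,D_iP+D_iP\,D_iW)\Big].$$
At order $z^0$ the operator $K$ lowers degrees. Hence $\Xi^{-1}=\sum_m(\mathscr N^{-1}K)^m\mathscr N^{-1}$ is well defined, each coefficient being a finite sum. Put
$$v_z=D\,\Xi^{-1}W=\sum_kz^kv^{[k]}.$$
The tuples $v^{[k]}$ are self-adjoint, because $K$ preserves self-adjointness. They have degree at most $d(k+1)-1$. A bar will now denote the corresponding object for $|W|$. The formula for $\Xi^{-1}$ shows that $v^{[k]}\ll\bar v^{[k]}$.

Define the symmetric bilinear form
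$${\rm Cov}_z(P,Q)=\sum_k\frac{z^k}{k!}\mathcal M_0(P,Q,W,\dots,W).$$
It vanishes on constants and commutators, and equals $\partial_y\tau_{zW+yQ}(P)|_{y=0}$. Apply (\ref{SD}) to $D_iP$ with the potential $zW+yQ$, sum over $i$, and differentiate at $y=0$. The result is
$${\rm Cov}_z(\Xi P,Q)=\sum_i\tau_z(D_iQ\,D_iP).$$
Taking $P=\Xi^{-1}W$ and using symmetry, we obtain
\begin{equation}\label{cont}
\partial_z\tau_z(Q)={\rm Cov}_z(Q,W)=\sum_i\tau_z(D_iQ\,v_{z,i}).
\end{equation}

\textbf{(2)} Define $\Theta_{a,h}\in\mathscr P^n[[a,h]]$ by
$$\partial_h\Theta_{a,h}=v_{a+h}(\Theta_{a,h}),\qquad\Theta_{a,0}=(x_1,\dots,x_n).$$
Realize $\s=(\s_1,\dots,\s_n)$ as $Z(0)\gg0$, and put $A_z=\Theta_{0,z}(\s)=\sum z^kA^{[k]}$. By induction, $A^{[k]}$ is a self-adjoint tuple of polynomials in $\s$ of degree at most $dk+1$, and $A^{[k]}\ll\bar A^{[k]}$.

By the chain rule and traciality, the functional $Q\mapsto\tau(Q(A_z))$ satisfies (\ref{cont}). It agrees with $\tau_z$ at order zero, and (\ref{cont}) determines all higher orders. So $\tau(Q(A_z))=\tau_z(Q)$, and likewise for $\bar A_z$. Lemma \ref{sum} with $U=|W|$ gives
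$$\|A^{[k]}\|\le\|\bar A^{[k]}\|\le C\rho^{-k}$$
for some $\rho>1$. Thus, for $0\le a\le1$, the series $A_a$ converges in $C^*(1,\s)$ and has law $\tau_{aW}$.

\textbf{(3)} It remains to recover $\s=A_0$ from $A_1$. Uniqueness for the formal differential equation gives
$$\Theta_{a,-h}(A_a)=A_{a-h},\qquad\bar\Theta_{a,h}(\bar A_a)=\bar A_{a+h}.$$
Write $\Theta_{a,-h}=\sum a^jh^l\Theta^{jl}$ and $\bar\Theta_{a,h}=\sum a^jh^l\bar\Theta^{jl}$. The coefficients are tuples of polynomials, and $\Theta^{jl}\ll\bar\Theta^{jl}$. Hence
$$B_{jlk}:=[z^k]\Theta^{jl}(A_z)\ \ll\ \bar B_{jlk}:=[z^k]\bar\Theta^{jl}(\bar A_z).$$
For real $a,h\ge0$, the terms of total degree $m$ in the two identities read
$$\sum_{j+l+k=m}a^{j+k}h^lB_{jlk}=(a-h)^mA^{[m]},\qquad\sum_{j+l+k=m}a^{j+k}h^l\bar B_{jlk}=(a+h)^m\bar A^{[m]}.$$
Each summand of the first sum is dominated by the whole second sum, so its norm is at most $C((a+h)/\rho)^m$. There are at most $(m+1)^2$ summands.

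If $0\le h\le a\le1$ and $h<\rho-1$, the triple series therefore converges absolutely. Summing first over $k$ gives
$$A_{a-h}=\sum_{j,l}a^jh^l\Theta^{jl}(A_a)\in C^*(1,A_a)^n.$$
Finitely many such steps lead from $a=1$ to $a=0$. Hence $C^*(1,A_1)=C^*(1,\s)$. \qed

\section{The quartic potential and a conjecture}

Let $n=1$ and $V=x^2/2+\lambda x^4/4$ with $-1/12<\lambda<0$. By \cite{BIPZ}, the planar series gives the moments of
$$\mu^\lambda(dx)=\frac1{2\pi}(1+2\lambda\alpha^2+\lambda x^2)\sqrt{4\alpha^2-x^2}\,1_{|x|\le2\alpha}\,dx,\qquad\alpha^2=\frac{\sqrt{1+12\lambda}-1}{6\lambda}.$$
Note that $V''(2\alpha)=2\sqrt{1+12\lambda}-1$ is negative for $\lambda<-1/16$. Let $\mu_t$ be the solution of (\ref{MV}) given by the free diffusion, and let $\mathcal W_\infty$ be the $L^\infty$ Wasserstein distance.

\begin{corollary}\label{Cor}
For each $\lambda\in(-1/12,0)$ there are $\delta_0,c,C>0$ such that
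$$\mathcal W_\infty(\mu_t,\mu^\lambda)\le Ce^{-ct}$$
whenever $\mu_0$ is supported in $[-\delta_0,\delta_0]$, or is within $\mathcal W_\infty$-distance $\delta_0$ of $\mu^\lambda$ or of the standard semicircle law. For $\lambda<-1/12$, the free diffusion starting from $0$ does not remain bounded.
\end{corollary}
{\it Proof}. The series $F_0(ax^4/4)$ has radius of convergence $1/12$ in $a$ \cite{BIPZ}. So the last assertion follows from Theorem \ref{Th1}(iii).

We check that $W=|\lambda|x^4/4$ is subcritical for $|\lambda|<1/12$. By \cite{BDG}, the series $\mathsf R=\partial_b^2F_0(ax^4/4+bx)$ and an auxiliary series $\mathsf S$ form the unique formal solution of
$$\mathsf R=1+3a(\mathsf R^2+\mathsf R\mathsf S^2),\qquad\mathsf S=b+a(\mathsf S^3+6\mathsf R\mathsf S).$$
For $0<a<1/12$ and $b=0$, we have $\mathsf S=0$ and $6a\mathsf R=1-\sqrt{1-12a}<1$. The Jacobian matrix of the right side is then $6a\mathsf R$ times the identity. The implicit function theorem gives a solution in positive numbers for small $b>0$, and by iteration this solution bounds the formal series. Also $\partial_bF_0$ vanishes at $b=0$ by parity. Thus $F_0(ax^4/4+bx)<\infty$, and choosing $a>|\lambda|$ proves subcriticality.

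Now apply Theorem \ref{Th1}(ii). By Weyl's inequality, the $\mathcal W_\infty$ distance between two spectral distributions is at most the norm distance between the operators. \qed

Our estimates use a disc of couplings of radius $\kappa>1$, and they degenerate as $W$ approaches the critical surface. We expect the following to remain true there.

\begin{conjecture}
Let $W$ have nonnegative coefficients, and suppose that $rW$ is subcritical for all $r<1$ and that $\tau_W(P)$ is finite for all $P$. Then the solution of (\ref{FSDE}) starting from $0$ is global and bounded, and converges strongly to a tuple with law $\tau_W$.
\end{conjecture}

\end{document}
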